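\documentclass[12pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{q}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\EE}{\mathbf E}
\newcommand{\inv}{^{-1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\renewcommand{\bar}{\overline}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{Superrigidity of exotic group $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
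We show that an exotic group $C^*$-algebra $C^*_E(G)$, regarded only as a $C^*$-algebra, can determine both the group $G$ and the ideal $E$ of the Fourier-Stieltjes algebra. Let $G$ be a countable icc virtually free group, and let $E$ lie between the $\ell^q$-ideal and the $\ell^p$-ideal, where $2<q\le p<\infty$. If $C^*_E(G)\cong C^*_D(H)$, where $H$ is any discrete group and $D$ is contained in its $\ell^p$-ideal, then some isomorphism of the groups carries $E$ to $D$. On the group von Neumann algebras, the given isomorphism is composed of this group isomorphism, a character, and an inner automorphism. In particular, for $2<q<\infty$ the algebra $C^*_{\ell^q}(G)$ remembers $G$ and $q$ among all discrete groups and all exponents. This fails for $q=2$ and for $q=\infty$.
\end{abstract}

\maketitle

\section{Introduction}

A nonamenable group $G$ can have many $C^*$-completions between $C^*(G)$ and $C^*_r(G)$. Kaliszewski, Landstad and Quigg \cite{KLQ} parametrized them by the weak*-closed invariant subspaces $E$ of $B(G)$ that contain $B_r(G)$. They proved that $C^*_E(G)$ carries the canonical coaction exactly when $E$ is an ideal, and such ideals are now called \emph{large}. This correspondence is one-to-one when $C^*_E(G)$ is given together with the quotient map from $C^*(G)$. We ask what can be recovered from the $C^*$-algebra alone.

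The motivating examples are the algebras $C^*_{\ell^p}(G)$ of Brown and Guentner \cite{BG}, whose large ideals we denote by $E_p(G)$. For free groups, Okayasu \cite{Oka}, and independently Higson and Ozawa, showed that these ideals are distinct for $2\le p\le\infty$. Distinct ideals can give isomorphic algebras: Buss, Echterhoff and Willett \cite{BEW} observe that the corresponding algebras of $SL(2,\mathbb R)$ are all isomorphic for $2<p<\infty$, and they leave open whether this happens for $\F_2$.

Let $G$ be a countable virtually free group with infinite conjugacy classes (icc), such as $\F_d$ with $2\le d\le\infty$ or $PSL(2,\Z)$. Let $H$ be an arbitrary discrete group. Our main results are as follows.
\begin{itemize}
\item Let $E$ and $D$ be large ideals with $E_q(G)\subset E\subset E_p(G)$ and $D\subset E_p(H)$, where $2<q\le p<\infty$. Then $C^*_D(H)\cong C^*_E(G)$ if and only if some group isomorphism $H\to G$ pulls $E$ back to $D$.
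\item Every isomorphism between these algebras induces a map $L(H)\to L(G)$ composed of such a group isomorphism, a character, and an inner automorphism.
\item If $C^*_{\ell^p}(H)\cong C^*_{\ell^q}(G)$ with $2<q<\infty$ and $1\le p\le\infty$, then $H\cong G$ and $p=q$.
\end{itemize}
(These are Theorem~\ref{main} and Corollary~\ref{lp}.) Thus, in this range, the correspondence of \cite{KLQ} classifies abstract $C^*$-algebras, and the group and the coaction need not be given in advance. The question from \cite{BEW} is the case $G=H=\F_2$ of the last statement.

The range $2<q<\infty$ is optimal. The groups $\Z_4*\Z$ and $(\Z_2\times\Z_2)*\Z$ have the same full and the same reduced $C^*$-algebra, although our theorem distinguishes their $\ell^q$-algebras. Also, $C^*_r(\F_\infty)$ does not determine $\F_\infty$ \cite{CHS}. The closest positive results we know are the W*-superrigidity theorems of Ioana, Popa and Vaes \cite{IPV}, which concern quite different groups, and the theorem of Gardella and Thiel \cite{GT} that Banach algebras of convolution operators on $L^p$, $p\ne2$, remember the group. We do not know whether the hypothesis $D\subset E_p(H)$ in the first statement can be removed.

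The proof compares two estimates. Certain matrix combinations of $N$ group elements have norm at most $2N^{1-1/p}$ in $C^*_{\ell^p}(H)$. Over a free group, elements with small and well spread Fourier coefficients give norm nearly $N$. So an isomorphism cannot spread out the Fourier coefficients of the group elements, and a criterion from \cite{IPV} then identifies it.

Section~\ref{prelim} collects known tools, including the upper estimate. In Section~\ref{separated} we obtain the lower estimate by constructing matrix-valued positive definite functions. In Section~\ref{random} we produce the data for this construction from a random walk. In Section~\ref{heights} we combine the two estimates, and in Section~\ref{isomorphisms} we prove the main results and give examples.

\section{Preliminaries}\label{prelim}

Groups are discrete, tensor products of $C^*$-algebras are minimal, and $\tr$ is the normalized trace on matrices. We write $u_g$ for the canonical unitaries and $\tau$ for the canonical trace in $C^*_E(G)$ or $L(G)$. For elements of these algebras put $\hat x(g)=\tau(xu_g^*)$ and
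\[
\<x,y\>=\sum_g\hat x(g)\bar{\hat y(g)},\qquad \|x\|_2=\<x,x\>^{1/2},\qquad \hgt(x)=\sup_g|\hat x(g)|.
\]
The \emph{height} $\hgt(x)$ of a matrix is the largest height of an entry. We identify finitely supported functions with elements of $\C[G]$. For $a\in M_s(C^*_r(G))$, the element $\bar a$ is obtained by conjugating all Fourier coefficients of all entries. The map $a\mapsto\bar a$ is a conjugate-linear $*$-automorphism.

A \emph{large ideal} is a nonzero weak*-closed $G$-invariant ideal $E$ of $B(G)$. It contains $B_r(G)$. If a representation $\pi$ factors through $C^*_E(G)$, then so does $\sigma\otimes\pi$ for every unitary representation $\sigma$. See \cite[Corollary~3.13 and Lemma~3.14]{KLQ}.

We use the definition of $C^*_{\ell^p}(G)$ from \cite{BG}. An \emph{$\ell^p$-representation} is one whose matrix coefficients on some dense subspace lie in $\ell^p(G)$, and $C^*_{\ell^p}(G)$ is the completion of $\C[G]$ in the supremum of the norms from these representations. Its dual $E_p(G)$ is a large ideal. It increases with $p$, equals $B_r(G)$ for $p\le2$, and equals $B(G)$ for $p=\infty$.

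Our first lemma is a matrix form of an argument from \cite{CHH}; compare \cite[Lemma~3.2]{Oka} and \cite{SW}.

\begin{lem}\label{upper}
Let $2\le p<\infty$ and $x=\sum_{e=1}^Nb_e\otimes u_{h_e}$, where $h_e\in H$ and the $b_e\in M_k$ are contractions. Then
\[
\|x\|_{M_k(C^*_{\ell^p}(H))}\le N^{1-2/p}\,\|x\|_{M_k(C^*_r(H))}^{2/p}.
\]
\end{lem}

\begin{proof}
Call the right-hand side $K$, and let $p'$ be conjugate to $p$. By interpolation between $\ell^1$ and $\ell^2$, convolution by $x$ or $x^*$ has norm at most $K$ on $\ell^{p'}(H;\C^k)$. So the entries of $(x^*x)^n$ have $\ell^{p'}$-norm at most $K^{2n}$. If $\pi$ is an $\ell^p$-representation, H\"older's inequality gives $\<(\mathrm{id}\otimes\pi)(x^*x)^n\xi,\xi\>=O(K^{2n})$ for a dense set of vectors $\xi$. The spectral measures of these vectors are supported in $[0,K^2]$, and the lemma follows.
\end{proof}

The next lemma is also known; see \cite[Corollary~3.9]{Oka} and \cite[Theorem~B]{ABSW}.

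\begin{lem}\label{trace}
If $G$ has trivial amenable radical and $E\subset E_p(G)$ is a large ideal, where $p<\infty$, then $\tau$ is the only tracial state on $C^*_E(G)$.
\end{lem}

\begin{proof}
A tracial state $\phi$ is a pointwise limit of positive definite functions in $\ell^p(G)$. For an integer $n\ge p/2$, the pointwise power $\phi^n$ therefore lies in $E_2(G)=B_r(G)$. By \cite{BKKO}, a group with trivial amenable radical has a unique tracial state on $C^*_r(G)$. Hence $\phi^n$, and so $\phi$, vanishes off the identity.
\end{proof}

Let $\gamma_1,\dots,\gamma_N$ freely generate $\F_N$, where $N\ge2$. By \cite[Theorem~8.2]{HT} there are finite-dimensional unitary representations $\sigma_n$ of $\F_N$ with $\|\sigma_n(f)\|\to\|\lambda(f)\|$ for all $f\in\C[\F_N]$. We fix such a sequence for each $N$. Finite-dimensional representations were used to test exotic norms in \cite{RW}.

\begin{lem}\label{strong}
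We have $\tr\sigma_n(v)\to0$ for $v\ne1$. If $T_1,\dots,T_N$ lie in an exact $C^*$-algebra, then
\[
\limsup_n\Bigl\|\sum_e\sigma_n(\gamma_e)\otimes T_e\Bigr\|\le2\max\Bigl\{\Bigl\|\sum_eT_e^*T_e\Bigr\|,\Bigl\|\sum_eT_eT_e^*\Bigr\|\Bigr\}^{1/2}.
\]
The same holds for the conjugate representations $\bar{\sigma_n}$.
\end{lem}

\begin{proof}
Every limit point of $\tr\circ\sigma_n$ is a tracial state on $C^*_r(\F_N)$, and so equals $\tau$. The $\sigma_n$ embed $C^*_r(\F_N)$ in $\prod M_{k_n}/\bigoplus M_{k_n}$. By exactness the left-hand side equals $\|\sum\lambda(\gamma_e)\otimes T_e\|$, for which the inequality is \cite[Proposition~1.1]{HP}. The $\bar{\sigma_n}$ have the same convergence property as the $\sigma_n$.
\end{proof}

From now on $F=\F_2$, and $W_j$ is the set of reduced words of length $j$. There are at most $5^j$ words of length at most $j$. Functions on $W_j$ are extended by zero.

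For $k\ge2$ let $\Omega_k$ be the set of left cosets of the diagonal in $F^k$. Each factor of $F^k$ acts freely on $\Omega_k$, so we get $k$ commuting representations of $C^*_r(F)$ on $\ell^2(\Omega_k)$. They give a representation $\pi_k$ of the $k$-th \emph{algebraic} tensor power of $M_s(C^*_r(F))$ on $\ell^2(\Omega_k)\otimes(\C^s)^{\otimes k}$. For $k=2$ this space is $\ell^2(F;M_s)$, and $\pi_2(a\otimes\bar b)y=ayb^*$. The case $k=2$ of the following lemma is due to Akemann and Ostrand \cite{AO}, and the proof is the usual one (see \cite[Chapter~15]{BO}).

\begin{lem}\label{AO}
The essential norm of $\pi_k(z)$ is at most $\|z\|_{\min}$.
\end{lem}

\begin{proof}
For $x\in\Omega_k$ represented by $(x_1,\dots,x_k)$, let $C$ be the convex hull of $x_1\inv,\dots,x_k\inv$ in the Cayley tree. The sets $C_i(x)=x_iC$ do not depend on the representative, and their common size tends to infinity as $x\to\infty$. For $g\in F^k$, the sets $C_i(gx)$ and $g_iC_i(x)$ differ in at most $2\sum_j|g_j|$ points. So the normalized indicator function $\xi_x\in\ell^2(F^k)$ of $\prod_iC_i(x)$ satisfies $\|\xi_{gx}-\lambda(g)\xi_x\|\to0$.

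Let $\pi$ be the permutation representation on $\ell^2(\Omega_k)$, and let $V$ be the isometry $\delta_x\mapsto\xi_x\otimes\delta_x$. Then $\pi(g)-V^*(\lambda\otimes\pi)(g)V$ is compact. Since $\lambda\otimes\pi$ is a multiple of $\lambda$, the lemma holds for finitely supported $z$. The general case follows by approximating the factors of each elementary tensor.
\end{proof}

Following \cite{IPV}, we detect heights by fourth powers. Put
\[
\Lambda(a)=\pi_4(a\otimes a\otimes\bar a\otimes\bar a)\qquad\text{for }a\in M_s(C^*_r(F)).
\]
The map $\Lambda$ preserves products and adjoints. Its matrix coefficients in the standard basis are the sums
\begin{equation}\label{coeff}
\sum_{g\in F}\hat a_1(y_1gx_1\inv)\,\hat a_2(y_2gx_2\inv)\,\bar{\hat a_3(y_3gx_3\inv)}\,\bar{\hat a_4(y_4gx_4\inv)},
\end{equation}
where $a_1,\dots,a_4$ are entries of $a$. If $\|a\|\le1$, each has modulus at most $\hgt(a)^2$. For every entry $a_1$, the sum $\sum_g|\hat a_1(g)|^4$ is one of these coefficients.

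\section{Separated families}\label{separated}

For a function $P$ on $W_\ell$ and $0\le j\le\ell$, let
\[
[P]_j=\bigl(P(xy)\bigr)_{x\in W_j,\,y\in W_{\ell-j}},
\]
regarded as an operator from $\ell^2(W_{\ell-j})$ to $\ell^2(W_j)$.

\begin{defn}
Let $m\ge1$ and $\ell>2m$. Functions $P_1,\dots,P_N$ on $W_\ell$ are \emph{$m$-separated} if
\begin{align*}
\Bigl\|\sum_e[P_e]_j^*[P_e]_j\Bigr\|&\le1\quad\text{for }0\le j\le\ell-m,\\
\Bigl\|\sum_e[P_e]_j[P_e]_j^*\Bigr\|&\le1\quad\text{for }m\le j\le\ell.
\end{align*}
\end{defn}

For point masses, this says that the $N$ words have distinct prefixes and distinct suffixes of length $m$. The goal of this section is the following estimate.

\begin{prop}\label{lower}
Let $N\ge2$ and $2<q<\infty$. Let $P_1,\dots,P_N$ be $m$-separated functions on $W_\ell$, and suppose that $\eta=\max_e\hgt(P_e)$ satisfies
\begin{equation}\label{flat}
N(5^mN\eta)^{q-2}\le1.
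\end{equation}
Then for all $y_1,\dots,y_N\in C^*_{\ell^q}(F)$,
\[
\liminf_n\Bigl\|\sum_e\bar{\sigma_n(\gamma_e)}\otimes y_e\Bigr\|\ge\frac1{20\ell}\Bigl|\sum_e\<y_e,P_e\>\Bigr|.
\]
\end{prop}

The right-hand side depends only on the images of the $y_e$ in $C^*_r(F)$. The proof uses a positive definite function modelled on Haagerup's functions $t^{|g|}$ \cite{Haa} and their operator-valued versions \cite{Boz}, with the $P_e$ in the role of free generators.

Put $t=1/(20\ell)$ and $I=\{\pm1,\dots,\pm N\}$. Fix $n$, let $\sigma_n$ act on $\C^k$, and for $e>0$ put
\[
\sigma_e=\sigma_n(\gamma_e),\qquad\sigma_{-e}=\sigma_e^*,\qquad P_{-e}(w)=\bar{P_e(w\inv)}.
\]
Write $T_{e,j}=[P_e]_j$. After the words indexing rows and columns are inverted, $T_{-e,j}$ is the adjoint of $T_{e,\ell-j}$. So $\|T_{e,j}\|\le1$ for all $e$ and $j$. By Lemma~\ref{strong} we may take $n$ so large that the last of the following estimates holds along with the first two:
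\begin{equation}\label{three}
\begin{aligned}
\Bigl\|\sum_{e\in I}T_{e,j}^*T_{e,j}\Bigr\|&\le2&&\text{for }j\le\ell-m,\\
\Bigl\|\sum_{e\in I}T_{e,j}T_{e,j}^*\Bigr\|&\le2&&\text{for }j\ge m,\\
\Bigl\|\sum_{e\in I}\sigma_e\otimes T_{e,j}\Bigr\|&\le5&&\text{for }m\le j\le\ell-m.
\end{aligned}
\end{equation}

A \emph{step} is a pair $(e,w)\in I\times W_\ell$, with \emph{label} $e$ and \emph{weight} $tP_e(w)\sigma_e$. Its \emph{reverse} $(-e,w\inv)$ has the adjoint weight. A \emph{chain} is a possibly empty sequence of steps $(e_1,w_1),\dots,(e_r,w_r)$ such that, for each $i<r$, we have $e_{i+1}\ne-e_i$ and fewer than $m$ letters of $w_{i+1}$ cancel in $w_iw_{i+1}$. The weight of a chain is the ordered product of the weights of its steps, and its \emph{value} is $w_1\cdots w_r$.

Let $\Psi^{(r)}(g)\in M_k$ be the sum of the weights of the chains with $r$ steps and value $g$, and put
\[
\Psi(g)=\sum_{r\ge0}\Psi^{(r)}(g).
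\]
Since $\ell>2m$, every $w_i$ contributes a letter to the reduced value. So the sum is finite and $\Psi(1)=1$. A chain with given value is determined by its labels and the $r-1$ cancelled words. Hence at most $(2N5^m)^r$ chains contribute to $\Psi^{(r)}(g)$, and
\begin{equation}\label{sup}
\|\Psi^{(r)}(g)\|\le(5^mN\eta)^r.
\end{equation}

\begin{lem}\label{positive}
The function $\Psi$ is positive definite.
\end{lem}

\begin{proof}
A chain started at $z\in F$ visits $z,zw_1,zw_1w_2,\dots$. Suppose that a step $(e,w)$ is taken from $z$, and that exactly $j$ letters of $w$ cancel in $zw$. Call the step \emph{ascending} if $j<m$, \emph{level} if $m\le j\le\ell-m$, and \emph{descending} if $j>\ell-m$. Reversing the step replaces $j$ by $\ell-j$.

If the step is not descending, then $zw$ ends with the last $m$ letters of $w$. In that case a step $(e',w')$ may follow it in a chain if and only if $e'\ne-e$ and $(e',w')$ is ascending from $zw$. Thus every chain consists of descending steps, then at most one level step, then ascending steps.

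Let $f:F\to\C^k$ be finitely supported. Let $X(z)$ be the sum, over all chains from $z$ having only ascending steps, of the weight applied to the value of $f$ at the endpoint. The empty chain is included. For $x\in W_m$, let $X_{e,x}(z)$ be the part of this sum in which the first step has label $e$ and a word beginning with $x$. Put
\[
X_e=\sum_xX_{e,x},\qquad Y_e=X-X_{-e}.
\]
These functions are finitely supported, because ascending steps increase length. For $\zeta\in\ell^2(F;\C^k)$ define $(R_{e,j}\zeta)(z)=\sum_wP_e(w)\zeta(zw)$, where the sum is over those $w\in W_\ell$ of which exactly $j$ letters cancel in $zw$.

A chain with no level step is, in a unique way, the reverse of an ascending chain from some $z$ followed by another ascending chain from $z$. Two nonempty ascending chains can be joined in this way exactly when their first steps have different labels and different prefixes of length $m$. A level step $(e,w)$ from $z$ can be followed by any ascending chain whose first label is not $-e$. It can be preceded by the reverse of any ascending chain from $z$ whose first label is not $e$. By inclusion and exclusion, $Q=\sum_{z,z'}\<\Psi(z\inv z')f(z'),f(z)\>$ is therefore given by
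\begin{equation}\label{form}
\begin{split}
Q={}&\|X\|^2-\sum_e\|X_e\|^2-\sum_x\Bigl\|\sum_eX_{e,x}\Bigr\|^2+\sum_{e,x}\|X_{e,x}\|^2\\
&+t\sum_{j=m}^{\ell-m}\sum_e\<\sigma_eR_{e,j}Y_e,Y_{-e}\>.
\end{split}
\end{equation}

For $z'\in F$ and $x\in W_j$ put
\[
(\tilde R_{e,j}\zeta)(z',x)=\sum_{\substack{y\in W_{\ell-j}\\ z'y\text{ reduced}}}P_e(xy)\,\zeta(z'y).
\]
Then $\tilde R_{e,j}=(1\otimes T_{e,j})U_j$, where $U_j$ is a contraction independent of $e$. We have $(R_{e,j}\zeta)(z)=(\tilde R_{e,j}\zeta)(z',x)$ when $z=z'x\inv$ is reduced, and $(R_{e,j}\zeta)(z)=0$ when $|z|<j$. So $R_{e,j}=V_j\tilde R_{e,j}$ with another such contraction $V_j$. Put $a=\|X\|$ and $b=(\sum_e\|X_e\|^2)^{1/2}$. From \eqref{three} and $Y_e=X-X_{-e}$ we get
\begin{align}
\Bigl(\sum_e\|\tilde R_{e,j}Y_e\|^2\Bigr)^{1/2}&\le\sqrt2a+b&&\text{for }j\le\ell-m,\label{col}\\
\Bigl\|\sum_e\sigma_e\tilde R_{e,j}Y_e\Bigr\|&\le5a+\sqrt2b&&\text{for }m\le j\le\ell-m,\label{mid}
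\end{align}
and the same bounds hold for $R_{e,j}$.

Since $X_e=t\sigma_e\sum_{j<m}R_{e,j}Y_e$ and $tm\le1/40$, \eqref{col} gives $b\le(\sqrt2a+b)/40$. Hence $b\le a/20$.

Next, $X_{e,x}(z)=0$ if all of $x$ cancels in $zx$. Otherwise $zx$ ends with the last letter of $x$, and $X_{e,x}(z)=t\sigma_e(\tilde R_{e,m}Y_e)(zx,x)$. The map $(z,x)\mapsto(zx,x)$ is injective and $t\le1/60$, so \eqref{mid} gives
\[
\sum_x\Bigl\|\sum_eX_{e,x}\Bigr\|^2\le t^2(5a+\sqrt2b)^2\le a^2/100.
\]

Finally, since $Y_{-e}=X-X_e$, the last term of \eqref{form} has modulus at most
\[
t\ell\bigl((5a+\sqrt2b)a+(\sqrt2a+b)b\bigr)\le3a^2/10.
\]
Thus $Q\ge(1-\frac1{400}-\frac1{100}-\frac3{10})a^2\ge0$.
\end{proof}

\begin{lem}\label{summable}
If \eqref{flat} holds, then the entries of $\Psi$ lie in $\ell^q(F)$.
\end{lem}

\begin{proof}
Define $X^{(r)}$, $X_e^{(r)}$, $a_r$ and $b_r$ as in the preceding proof, using only chains with $r$ steps. Then $a_0=\|f\|$, $b_0=0$, and
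\[
X_e^{(r+1)}=t\sigma_e\sum_{j<m}R_{e,j}\bigl(X^{(r)}-X^{(r)}_{-e}\bigr).
\]
As before, $b_{r+1}\le(\sqrt2a_r+b_r)/40$. For $r\ge1$ we have $a_r\le\sqrt{2N}\,b_r$, and so $b_{r+1}\le(\sqrt N/10)b_r$. It follows that $a_r\le(\sqrt N/10)^r\|f\|$ for all $r$.

Every chain started at $1$ is ascending, so $X^{(r)}(1)=\sum_g\Psi^{(r)}(g)f(g)$. Hence each entry $\psi$ of $\Psi^{(r)}$ has $\ell^2$-norm at most $(\sqrt N/10)^r$. By \eqref{sup} and \eqref{flat},
\[
\sum_g|\psi(g)|^q\le(N/100)^r(5^mN\eta)^{r(q-2)}\le100^{-r}.
\]
The $\ell^q$-norms are thus summable over $r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
Apply the construction to the family $(\bar{P_e})$, which satisfies the same hypotheses, and write $\Psi_n$ for the function obtained from $\sigma_n$. By the two lemmas, its minimal unitary dilation is an $\ell^q$-representation. So $\Psi_n$ extends to a unital completely positive map $C^*_{\ell^q}(F)\to M_k$. The functional $b\otimes y\mapsto\tr(b^{\mathsf T}\Psi_n(y))$ is a state on $M_k\otimes C^*_{\ell^q}(F)$. Therefore
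\[
\Bigl\|\sum_e\bar{\sigma_n(\gamma_e)}\otimes y_e\Bigr\|\ge\Bigl|\sum_e\tr\bigl(\sigma_n(\gamma_e)^*\Psi_n(y_e)\bigr)\Bigr|.
\]
The labels of a chain spell a reduced word in $\F_N$. By Lemma~\ref{strong}, only one-step chains with label $e$ contribute to the limit of $\tr(\sigma_n(\gamma_e)^*\Psi_n(u_g))$, which is therefore $t\bar{P_e(g)}$. These functionals are contractive, so $\tr(\sigma_n(\gamma_e)^*\Psi_n(y))\to t\<y,P_e\>$ for every $y\in C^*_{\ell^q}(F)$.
\end{proof}

\section{Random products}\label{random}

Let $\beta$ be a homomorphism from a group $H$ to the unitary group of $M_s(C^*_r(F))$. Let $S\subset H$ be finite and symmetric, with $1\in S$. We write $\avg$ for the average over $h\in S$.

\begin{prop}\label{families}
Suppose that
\[
\bigl\|\avg\beta(h)\otimes\bar{\beta(h)}\bigr\|_{\min}<1\qquad\text{and}\qquad\bigl\|\avg\Lambda(\beta(h))\bigr\|<1.
\]
Then for every $\delta\in(0,1)$ there are $N\ge1/\delta$, elements $h_1,\dots,h_N\in H$, a matrix position $(i,i')$, and $m$-separated functions $P_1,\dots,P_N$ on some $W_\ell$, such that
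\[
\ell\le N^\delta,\qquad\hgt(P_e)\le(5^mN)^{-1/\delta},\qquad\Bigl|\sum_e\<\beta(h_e)_{ii'},P_e\>\Bigr|\ge N^{1-\delta}.
\]
\end{prop}

Nothing is assumed about the decay of the Fourier coefficients of $\beta(h)$. We therefore approximate long products letter by letter. This loses correlation at an exponential rate, but the rate can be made as small as we like, and the degrees grow only linearly.

Fix $\rho<1$ larger than both norms in the hypothesis. An \emph{$\epsilon$-approximation} is a family $(a_h)_{h\in S}$ in $M_s(\C[F])$ with $a_{h\inv}=a_h^*$, $\|a_h\|\le1$ and $\|a_h-\beta(h)\|\le\epsilon$, in the reduced norm. These exist for all $\epsilon>0$. For $\omega=(h_1,\dots,h_k)\in S^k$ put $a_\omega=a_{h_1}\cdots a_{h_k}$ and $\beta(\omega)=\beta(h_1\cdots h_k)$. Random words will be uniformly distributed. We give $\ell^2(F;M_s)$ the inner product $\<y,y'\>=(\tr\otimes\tau)(y'^*y)$.

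\begin{lem}\label{moments}
There is $\epsilon_0>0$ with the following properties. Let $a$ and $a'$ be $\epsilon$- and $\epsilon'$-approximations, where $\epsilon,\epsilon'\le\epsilon_0$.
\begin{enumerate}
\item If $A$ is a fixed entry of $a_\omega$, for random $\omega\in S^k$, then
\[
\EE|\<A,\zeta\>|^2\le\rho^k\|\zeta\|_2^2\quad\text{for }\zeta\in\ell^2(F),\qquad\text{and}\qquad\EE\hgt(A)^4\le\rho^k.
\]
\item For all large $k$, all even $n$, and independent random $\omega,\omega'\in S^k$ and $\mu\in S^n$,
\[
\EE\bigl\<a_\omega a'_\mu a_{\omega'},\beta(\omega)\beta(\mu)\beta(\omega')\bigr\>\ge\tfrac1{16}(1-\epsilon)^{2k}(1-\epsilon')^n.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) For small $\epsilon$, both $\avg a_h\otimes\bar{a_h}$ and $\avg\Lambda(a_h)$ have norm at most $\rho$. Their $k$-th powers are $\EE\,a_\omega\otimes\bar{a_\omega}$ and $\EE\,\Lambda(a_\omega)$. For a unit vector $\zeta$, the number $\EE|\<A,\zeta\>|^2$ is a coefficient of the first between unit vectors. By \eqref{coeff}, $\EE\sum_g|\hat A(g)|^4$ is a coefficient of the second.

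(2) Define self-adjoint contractions on $\ell^2(F;M_s)$ by
\begin{gather*}
T_0y=\avg\beta(h)^*y\beta(h),\\
Ty=\avg\beta(h)^*ya_h,\qquad T'y=\avg\beta(h)^*ya'_h.
\end{gather*}
The expectation in (2) equals $\<T^kT'^nT^k1,1\>=\<T'^ny,y\>$, where $y=T^k1$.

By Lemma~\ref{AO}, the essential norm of $T_0$ is less than $1$. Also $T_01=1$, and $T_0\ge-1+2/|S|$ because $1\in S$. So there is $\kappa>0$ such that the spectrum of $T_0$ lies in $[-1+2\kappa,1-2\kappa]\cup\{1\}$. If $\epsilon<\kappa$, the spectrum of $T$ lies in $[-1+\kappa,1-\kappa]\cup[1-\epsilon,1]$, and similarly for $T'$.

Let $Q_0$, $Q$ and $Q'$ be the spectral projections of $T_0$, $T$ and $T'$ for $(1-\kappa,1]$. Choose $\epsilon_0<\kappa$ so small that $Q$ and $Q'$ are within $1/4$ of $Q_0$. Then $\|Q1\|\ge3/4$, and for large $k$,
\begin{align*}
\|Q'y\|&\ge\tfrac12\|Qy\|-\|(1-Q)y\|\\
&\ge\tfrac38(1-\epsilon)^k-(1-\kappa)^k\ge\tfrac14(1-\epsilon)^k.
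\end{align*}
Since $n$ is even, $\<T'^ny,y\>\ge(1-\epsilon')^n\|Q'y\|^2$.
\end{proof}

If $f$ and $f'$ are functions on $W_d$ and $W_{d'}$, and $0\le c\le\min(d,d')$, let $f\star_cf'$ be the restriction of the product $ff'\in\C[F]$ to $W_{d+d'-2c}$. For a reduced word $xy$ with $|x|=d-c$ and $|y|=d'-c$,
\begin{equation}\label{star}
(f\star_cf')(xy)=\sum_{v\in W_c}f(xv)f'(v\inv y).
\end{equation}
The Cauchy-Schwarz inequality gives $\|f\star_cf'\|_2\le\|f\|_2\|f'\|_2$, as in \cite[Lemma~1.3]{Haa}.

\begin{proof}[Proof of Proposition~\ref{families}]
We first choose the parameters. Take $\epsilon\le\epsilon_0$ with $(1-\epsilon)^2\ge\rho^{\delta/40}$, and an $\epsilon$-approximation $a$ supported on words of length at most $R$. For $k\ge1$ put
\[
N=\lfloor\rho^{-k/4}\rfloor,\qquad m=Rk+1,\qquad n=Ck.
\]
Here $C$ is an even integer, independent of $k$, so large that
\begin{equation}\label{C}
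\rho^n\,5^{4m}(5^mN)^{4/\delta}\le N^{-2}\quad\text{for all }k\ge1.
\end{equation}
Then take $\epsilon'\le\epsilon_0$ with $(1-\epsilon')^C\ge\rho^{\delta/40}$, and an $\epsilon'$-approximation $a'$. All these choices are now fixed, and $k$ will be taken large.

\emph{A homogeneous random function.} The expectation in Lemma~\ref{moments}(2) is at least $\frac1{16}(2N)^{-\delta/5}$. Expanding the matrix products, we find fixed entries $A$, $M$, $B$ of $a_\omega$, $a'_\mu$, $a_{\omega'}$, and a fixed entry $U=(\beta(\omega)\beta(\mu)\beta(\omega'))_{ii'}$, with
\[
\re\EE\<AMB,U\>\ge c_0N^{-\delta/5},
\]
where $c_0>0$ does not depend on $k$. All four entries are contractions in $C^*_r(F)$. The elements $A,M,B$ are independent, $A$ and $B$ are supported on words shorter than $m$, and $M$ is supported on words of length $O(k)$.

Let $M^0$ be the restriction of $M$ to words of length at most $4m$. By Lemma~\ref{moments}(1) and \eqref{C}, $\EE\|M^0\|_2^2\le5^{4m}\rho^n\le N^{-2}$. So $|\EE\<AM^0B,U\>|\le N\inv$.

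Write $A_d$ for the restriction of $A$ to $W_d$, and similarly for $M$ and $B$. The element $A(M-M^0)B$ is a sum of $O(k^5)$ terms
\begin{equation}\label{P}
P=(A_{d_1}\star_{c_1}M_{d_2})\star_{c_2}B_{d_3}=A_{d_1}\star_{c_1}(M_{d_2}\star_{c_2}B_{d_3}),
\end{equation}
with $d_1,d_3<m$ and $d_2>4m$. The two expressions agree because the cancellations at the two ends of $M_{d_2}$ cannot meet. Since $N$ grows exponentially in $k$, for large $k$ some nonrandom choice of $d_1,d_2,d_3,c_1,c_2$ gives
\begin{equation}\label{corr}
\re\EE\<P,U\>\ge N^{-\delta/2}.
\end{equation}
Fix this choice. Then $\|P\|_2\le1$, and $P$ is supported on $W_\ell$, where $\ell=d_1+d_2+d_3-2c_1-2c_2$. We have $\ell>2m$ and $\ell=O(k)$, so $\ell\le N^\delta$ for large $k$.

\emph{Separation.} We claim that
\begin{equation}\label{expected}
\EE\|[P]_j\zeta\|^2\le\rho^k\|\zeta\|^2\qquad\text{for }j\le\ell-m\text{ and }\zeta\in\ell^2(W_{\ell-j}).
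\end{equation}
Put $J=A_{d_1}\star_{c_1}M_{d_2}$. Write words in $W_{\ell-j}$ as $yz$ with $|z|=d_3-c_2$. Here $y$ is nonempty, because $|z|<m\le\ell-j$. So $xyz$ is reduced whenever $xy$ and $yz$ are, and \eqref{star} gives
\begin{gather*}
([P]_j\zeta)(x)=\sum_{v\in W_{c_2}}\sum_zB_{d_3}(v\inv z)Z_x(v,z),\\
\text{where}\quad Z_x(v,z)=\sum_yJ(xyv)\zeta(yz).
\end{gather*}
By the Cauchy-Schwarz inequality, $\sum_x\|Z_x\|_2^2\le\|J\|_2^2\|\zeta\|^2\le\|\zeta\|^2$. The $Z_x$ are independent of $B$, so \eqref{expected} follows from Lemma~\ref{moments}(1). The second expression in \eqref{P} gives in the same way $\EE\|[P]_j^*\zeta\|^2\le\rho^k\|\zeta\|^2$ for $j\ge m$.

Take $N$ independent samples of $(\omega,\mu,\omega')$. Let $P_e$ and $U_e$ be the resulting values of $P$ and $U$, and let $h_e\in H$ be the product of the letters of the $e$-th sample. Thus $U_e=\beta(h_e)_{ii'}$. For $e\ne e'$ and $j\le\ell-m$, applying \eqref{expected} to the columns of $[P_{e'}]_j^*$ gives $\EE\|[P_e]_j[P_{e'}]_j^*\|_{HS}^2\le\rho^k$. Moreover,
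\begin{align*}
\Bigl\|\sum_e[P_e]_j^*[P_e]_j\Bigr\|&=\bigl\|\bigl([P_e]_j[P_{e'}]_j^*\bigr)_{e,e'}\bigr\|\\
&\le1+\Bigl(\sum_{e\ne e'}\|[P_e]_j[P_{e'}]_j^*\|_{HS}^2\Bigr)^{1/2}.
\end{align*}
This exceeds $2$ with probability at most $N^2\rho^k\le N^{-2}$. The other separation condition is treated likewise. So the family $(P_e/\sqrt2)$ is $m$-separated except with probability at most $2(\ell+1)N^{-2}$.

\emph{Height.} Both $A$ and $B$ have $\ell^1$-norm at most $5^{m/2}$, so $\hgt(P)\le5^m\hgt(M)$. By Lemma~\ref{moments}(1), Markov's inequality and \eqref{C}, the probability that $\hgt(P_e)>(5^mN)^{-1/\delta}$ for some $e$ is at most $N\inv$.

\emph{Correlation.} The variable $N\inv\re\sum_e\<P_e,U_e\>$ is at most $1$. By \eqref{corr}, it is at least $\frac12N^{-\delta/2}$ with probability at least $\frac12N^{-\delta/2}$. For large $k$ this probability exceeds $2(\ell+1)N^{-2}+N\inv$. So some sample has all three properties, and for large $k$ the family $(P_e/\sqrt2)$ is as required.
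\end{proof}

\section{Heights}\label{heights}

We now play the two estimates against each other. The homomorphism in the next theorem need not be injective, surjective, or trace-preserving.

\begin{thm}\label{height}
Let $H$ be a nonamenable exact group, let $2\le p<\infty$ and $2<q<\infty$, and let
\[
\phi:C^*_{\ell^p}(H)\to M_s\bigl(C^*_{\ell^q}(F)\bigr)
\]
be a unital $*$-homomorphism. Then $\inf_{h\in H}\hgt(\phi(u_h))>0$.
\end{thm}

\begin{proof}
Let $\beta(h)$ be the image of $\phi(u_h)$ in $M_s(C^*_r(F))$. Let $S\ni1$ be a finite symmetric set that generates a nonamenable subgroup of $H$. For every unitary representation $\sigma$ of $H$, the representation $\beta\otimes\sigma$ factors through $C^*_{\ell^p}(H)$. By Lemma~\ref{upper} and Kesten's theorem,
\[
\bigl\|\avg\beta(h)\otimes\sigma(h)\bigr\|\le\bigl\|\avg\lambda(h)\bigr\|^{2/p}<1.
\]
Taking $\sigma=\bar\beta$ gives the first hypothesis of Proposition~\ref{families}. Taking $\sigma=\beta\otimes\bar\beta\otimes\bar\beta$ and using Lemma~\ref{AO}, we see that $L_S=\avg\Lambda(\beta(h))$ has essential norm less than $1$.

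Suppose that $\|L_S\|<1$. Apply Proposition~\ref{families} with $\delta$ so small that
\[
(1/\delta-1)(q-2)\ge1,\qquad\delta<1/(4p),\qquad1/\delta>40^{2p}.
\]
The first condition gives \eqref{flat}. The map $x\mapsto\phi(x)_{ii'}$ is completely contractive. So Proposition~\ref{lower}, followed by Lemmas~\ref{upper} and \ref{strong}, gives
\begin{align*}
\frac{N^{1-2\delta}}{20}&\le\liminf_n\Bigl\|\sum_e\bar{\sigma_n(\gamma_e)}\otimes\phi(u_{h_e})_{ii'}\Bigr\|\\
&\le\limsup_n\Bigl\|\sum_e\bar{\sigma_n(\gamma_e)}\otimes u_{h_e}\Bigr\|_{M_{k_n}(C^*_{\ell^p}(H))}\\
&\le N^{1-2/p}(2\sqrt N)^{2/p}\le2N^{1-1/p}.
\end{align*}
The exactness of $C^*_r(H)$ is used in the last line. Thus $N^{1/(2p)}\le40$, which contradicts $N\ge1/\delta$.

Hence $\|L_S\|=1$. As $1\in S$, the number $-1$ is not in the spectrum of $L_S$. So $1$ is an eigenvalue of finite multiplicity. Its eigenspace consists of the vectors fixed by $\Lambda(\beta(h))$ for all $h\in S$. These nonzero finite-dimensional spaces decrease as $S$ increases, so some unit vector $\xi$ is fixed by all of $H$. Choose a finitely supported $\xi_0$ with $\|\xi_0\|\le1$ and $\|\xi-\xi_0\|\le1/4$. By \eqref{coeff},
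\[
\tfrac12\le\bigl|\<\Lambda(\beta(h))\xi_0,\xi_0\>\bigr|\le\|\xi_0\|_{\ell^1}^2\hgt(\beta(h))^2\qquad\text{for all }h\in H.\qedhere
\]
\end{proof}

\section{Exotic isomorphisms}\label{isomorphisms}

The criterion we need is \cite[Theorem~3.1]{IPV}. Let $H$ and $G$ be countable icc groups with $L(H)=L(G)$, and suppose that the canonical unitaries $v_h$ of $H$ have $G$-heights bounded away from $0$. Then there are a group isomorphism $\theta:H\to G$, a character $\chi$ of $H$, and a unitary $w\in L(G)$ such that $v_h=\chi(h)w^*u_{\theta(h)}w$ for all $h$.

This conclusion concerns only the von Neumann algebra, which does not depend on $E$. The next lemma shows that it nevertheless controls the ideal.

\begin{lem}\label{transfer}
Let $G$ be countable and residually finite, let $D$ and $E$ be large ideals of $B(G)$, and let $\alpha:C^*_D(G)\to C^*_E(G)$ be a $*$-homomorphism. Suppose that the image of $\alpha(u_g)$ in $L(G)$ is $\chi(g)w^*u_gw$ for all $g$, where $\chi$ is a character and $w\in L(G)$ is unitary. Then $E\subset D$.
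\end{lem}

\begin{proof}
It suffices to show that every state $\phi\in E$ lies in $D$. Choose finite-dimensional unitary representations $\nu_n$ of $G$ with $\tr\nu_n(g)\to0$ for $g\ne1$. Since $E$ is an ideal, $u_g\mapsto\phi(g)\nu_n(g)$ extends to a unital completely positive map $\Phi_n$ on $C^*_E(G)$. For $g\in G$ and $y\in C^*_E(G)$ we have
\[
\tr\bigl(\nu_n(g)^*\Phi_n(y)\bigr)\to\phi(g)\hat y(g).
\]
Indeed, this holds for $y\in\C[G]$, and the functionals are contractive.

Since $D$ is an ideal, $u_g\mapsto\bar{\chi(g)}\,\bar{\nu_n(g)}\otimes\alpha(u_g)$ extends to a $*$-homomorphism on $C^*_D(G)$. For $a\in\C[G]$, compose it with the positive functional $b\otimes y\mapsto\tr(b^{\mathsf T}\Phi_n(a^*ya))$. This shows that
\[
g\mapsto\bar{\chi(g)}\tr\bigl(\nu_n(g)^*\Phi_n(a^*\alpha(u_g)a)\bigr)
\]
is a positive definite function in $D$. Pointwise limits of such functions remain in $D$, since they are bounded weak* limits. Letting $n\to\infty$, we find that $D$ contains the positive definite function
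\[
g\mapsto\phi(g)\,\tau\bigl((wa)^*u_g(wa)u_g^*\bigr).
\]
Now let $a\to w^*$ in $\|\cdot\|_2$. The pointwise limit is $\phi$.
\end{proof}

\begin{thm}\label{main}
Let $G$ be a countable icc virtually free group, and let $H$ be any discrete group. Let $E\subset B(G)$ and $D\subset B(H)$ be large ideals with
\[
E_q(G)\subset E\subset E_p(G)\qquad\text{and}\qquad D\subset E_p(H)
\]
for some $2<q\le p<\infty$. Then $C^*_D(H)\cong C^*_E(G)$ if and only if there is a group isomorphism $\theta:H\to G$ with $D=\{f\circ\theta:f\in E\}$.

Moreover, for every $*$-isomorphism $\alpha:C^*_D(H)\to C^*_E(G)$ there are such a $\theta$, a character $\chi$ of $H$, and a unitary $w\in L(G)$ for which the image of $\alpha(u_h)$ in $L(G)$ is
\[
\chi(h)\,w^*u_{\theta(h)}w\qquad\text{for all }h\in H.
\]
\end{thm}

\begin{proof}
An isomorphism $\theta$ as in the statement induces an isomorphism of the $C^*$-algebras. Conversely, let $\alpha$ be given.

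Let $G_0$ be a free normal subgroup of finite index $s$ in $G$. It is nonabelian because $G$ is icc. An amenable normal subgroup of $G$ meets $G_0$ trivially, so it is finite, and hence trivial. By Lemma~\ref{trace}, $C^*_E(G)$ has a unique tracial state, so $\alpha$ preserves the canonical traces. It therefore induces isomorphisms $C^*_r(H)\cong C^*_r(G)$ and $L(H)\cong L(G)$. In particular $H$ is countable, icc, nonamenable and exact.

Embed $G_0$ in $F$, and choose coset representatives $t_1,\dots,t_s$ for $G/G_0$. Define a unital $*$-homomorphism $\iota:\C[G]\to M_s(\C[F])$ by
\[
\iota(u_g)_{ij}=\begin{cases}u_{t_i\inv gt_j}&\text{if }t_i\inv gt_j\in G_0,\\0&\text{otherwise.}\end{cases}
\]
If $\pi$ is an $\ell^q$-representation of $F$, then $(\mathrm{id}\otimes\pi)\circ\iota$ is induced from $\pi|_{G_0}$, and is an $\ell^q$-representation of $G$. So $\iota$ extends to the $\ell^q$-completions. Every nonzero Fourier coefficient of an entry of $\iota(x)$ is a Fourier coefficient of $x$, and so $\hgt(\iota(x))\le\hgt(x)$.

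Apply Theorem~\ref{height} to the composition
\[
C^*_{\ell^p}(H)\to C^*_D(H)\xrightarrow{\ \alpha\ }C^*_E(G)\to C^*_{\ell^q}(G)\xrightarrow{\ \iota\ }M_s\bigl(C^*_{\ell^q}(F)\bigr).
\]
It gives $\inf_h\hgt(\alpha(u_h))>0$. Now \cite[Theorem~3.1]{IPV} provides $\theta$, $\chi$ and $w$.

Identify $H$ with $G$ by means of $\theta$. The group $G$ is residually finite, and both $\alpha$ and $\alpha\inv$ have the form required in Lemma~\ref{transfer}. Thus $E\subset D$ and $D\subset E$.
\end{proof}

For the $\ell^p$-algebras no hypothesis on the second algebra remains.

\begin{cor}\label{lp}
Let $G$ be a countable icc virtually free group and $2<q<\infty$. If $H$ is any discrete group, $1\le p\le\infty$, and $C^*_{\ell^p}(H)\cong C^*_{\ell^q}(G)$, then $H\cong G$ and $p=q$.
\end{cor}

\begin{proof}
By Lemma~\ref{trace}, $C^*_{\ell^q}(G)$ has no one-dimensional representation, so $p<\infty$. Theorem~\ref{main}, with upper exponent $\max(p,q)$, gives $H\cong G$ and $E_p(G)=E_q(G)$. Embed $F$ in $G$, and for $0<t<1$ extend the function $t^{|g|}$ on $F$ by zero. By \cite[Corollary~3.5]{Oka}, for $2\le r<\infty$ this function belongs to $E_r(G)$ exactly when $t\le3^{-1/r}$. Hence $\max(p,2)=q$, and so $p=q$.
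\end{proof}

\begin{rem}
The inclusion $E\subset E_p(G)$ was used only to show that $\alpha$ preserves the traces. By Lemma~\ref{trace} it can be omitted when $H$ has trivial amenable radical. So if $G$ and $H$ are both countable, icc and virtually free, then the conclusion of Theorem~\ref{main} holds whenever one of the two ideals contains some $E_q$ with $q>2$ and the other is contained in some $E_p$ with $p<\infty$.
\end{rem}

\begin{ex}
Let $G=\Z_4*\Z$ and $H=(\Z_2\times\Z_2)*\Z$. Both groups are icc and virtually free. The group algebras of the two finite factors are both $\C^4$ with the uniform trace. Taking free products, we get $C^*(G)\cong C^*(H)$ and $C^*_r(G)\cong C^*_r(H)$. Thus Corollary~\ref{lp} fails for $q=2$ and for $q=\infty$, while $C^*_{\ell^q}(G)\not\cong C^*_{\ell^q}(H)$ for every $q$ in between.
\end{ex}

\begin{ex}
Theorem~\ref{main} also covers ideals outside the family $E_r(G)$. Let $G$ be free on $a,b,c$, put $K=\<a,b\>$ and $K'=\<a,c\>$, and let $2<q<p<\infty$. Complete $\C[G]$ using the $\ell^q$-representations of $G$ together with the representations induced from $\ell^p$-representations of $K$. Both classes are stable under tensoring with arbitrary representations of $G$, so this defines a large ideal $E$ with $E_q(G)\subset E\subset E_p(G)$. Every conjugate of $K$ meets $K'$ in a cyclic group, so the induced representations are tempered on $K'$. Hence $E$ restricts to $E_p(K)$ on $K$ and to $E_q(K')$ on $K'$, and it is not invariant under the automorphisms of $G$.
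\end{ex}

We have not classified the algebras $C^*_E(G)$ for all large ideals. Our lower estimate needs one ideal to contain some $E_q$, and our upper estimate needs the other to lie in some $E_p$. We end with the two problems that this leaves.

\begin{q}
Does Theorem~\ref{main} hold for every large ideal $D$ of $B(H)$? If $D$ and $E$ are arbitrary large ideals of $B(\F_2)$ with $C^*_D(\F_2)\cong C^*_E(\F_2)$, must they differ by an automorphism of $\F_2$?
\end{q}

\end{document}
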